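\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\les}{\lesssim}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tq}{\tilde q}
\newcommand{\pp}{\mathfrak p}
\newcommand{\KK}{\mathfrak K}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gibbs dynamics on arbitrary three-dimensional domains]{Invariant Gibbs dynamics for the Coulomb Hartree equation on arbitrary three-dimensional domains}
\author{Claude}
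\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Hartree equation with Coulomb interaction and Gibbs initial data on an arbitrary open subset of a closed three-dimensional Riemannian manifold. This covers every bounded open subset of $\R^3$. Neither symmetry of the data nor regularity of the boundary is assumed. We prove that the Galerkin flows converge, globally in time, to a unique flow which preserves the Gibbs measure. The proof uses no dispersive estimate. It rests on an Osgood inequality for the renormalized density of the solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the defocusing Hartree equation
\begin{equation}\label{H}
\begin{cases}
i\partial_tu=(1-\Delta)u+\big(W\!:\!|u|^2\!:\big)u,\\
u(0)=u_0,\qquad u|_{\R\times\partial\Omega}=0,
\end{cases}
\qquad (t,x)\in\R\times\Omega .
\end{equation}
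Here $\Omega$ is any nonempty open subset of a closed smooth Riemannian manifold $M$ of dimension three, possibly $M$ itself. Functions on $\Omega$ are extended by zero. The interaction $W$ is a real symmetric pseudodifferential operator of order $-2$ on $M$. We assume that it commutes with $\Delta_M$ and that $\ip{h,Wh}\ge0$ for real $h\in L^2(\Omega)$.

One example is $W=(1-\Delta_M)^{-1}$. The main example is the Schr\"odinger--Poisson equation on a bounded open set $\Omega\subset\R^3$, where
\[
Wh(x)=\int_\Omega\frac{h(y)}{4\pi|x-y|}\,dy,\qquad x\in\Omega .
\]
To put it in our setting, place $\Omega$ in a large flat torus and cut off the kernel smoothly outside $\Omega-\Omega$.

An invariant Gibbs measure gives Poincar\'e recurrence once the solutions are known to form a flow. Bourgain \cite{B94,B96} and Deng, Nahmod and Yue \cite{DNY2} constructed such flows for the nonlinear Schr\"odinger equation on $\T$ and $\T^2$. Tzvetkov \cite{Tz1,Tz2} asked what happens in other geometries, beginning with radial data on the disc. After the work of Bourgain and Bulut \cite{BB2}, Forlano and Wang \cite{FW} settled that case for all odd powers. Their paper is our starting point. Radial data on the three-dimensional ball were treated in \cite{BB3,BCST}.

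Radial symmetry reduces these problems to one space variable, with explicit eigenfunctions. Without symmetry, compactness methods give solutions on general domains but do not give uniqueness \cite{BTT,OT,AFS}. We construct a unique Gibbs flow in dimension three with no assumption on the geometry.

\subsection{The Hartree equation in dimension three}

For interactions of order $-\beta$ on $\T^3$, Bourgain \cite{B97} proved invariance of the Gibbs measure when $\beta>2$. Deng, Nahmod and Yue \cite{DNYH} reached $\beta>1-\eps$, which includes the Coulomb case $\beta=2$. These are the closest earlier results, and both depend on Fourier analysis on the torus. Hartree Gibbs measures also arise as limits of Bose gases, including trapped ones \cite{FKSS,LNR}, and the dynamical limit has been studied on tori \cite{NZZ}. We know of no earlier construction of a Gibbs flow for a Schr\"odinger equation on a general three-dimensional domain or manifold, even with a smooth interaction.

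\subsection{The Gibbs measure}

Let $A=1-\Delta$ with Dirichlet conditions on $\Omega$. Put $G=A^{-1}$ and $H^\sigma=D(A^{\sigma/2})$. For dyadic $N$ let $P_N=\mathbf 1(A\le N^2)$, and let $P_\infty=\mathrm{Id}$. The Gaussian free field $\mu$ is the law of $\sum_n g_nG^{1/2}e_n$, where $\{e_n\}$ is an orthonormal eigenbasis of $A$ and the $g_n$ are independent standard complex Gaussians. It lives on $H^{-\sigma}$ for every $\sigma>\frac12$, and its samples have infinite mass. Define
\[
\vr_N(u)=|P_Nu|^2-\E_\mu|P_Nu|^2,\qquad
\mathcal V_N=\tfrac12\ip{\vr_N,W\vr_N},\qquad
d\nu_N=Z_N^{-1}e^{-(\mathcal V_N-\E_\mu\mathcal V_N)}d\mu ,
\]
with $Z_N$ chosen so that $\nu_N$ is a probability measure.

\begin{proposition}\label{P:meas}
The functions $\vr_N$ converge in $L^2(\mu;H^{-2}(M))$ to a limit $\vr_\infty(u)=\,:\!|u|^2\!:$. The densities $d\nu_N/d\mu$ converge in $L^p(\mu)$, for every $p<\infty$, to an almost everywhere positive function.
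\end{proposition}

The limit $\nu$ of the $\nu_N$ is the Gibbs measure of \eqref{H}.

\subsection{Main results}

For $N\le\infty$ consider
\begin{equation}\label{HN}
i\partial_tu=Au+P_N\phi P_Nu,\qquad \phi=W\vr_N(u).
\end{equation}
The case $N=\infty$ is \eqref{H}. The potential $\phi$ will have H\"older regularity $1-$, so that $\phi u$ is a classical product in $H^{-5/8}$. Solutions are always understood in the Duhamel sense. For $N<\infty$, \eqref{HN} is a finite-dimensional Hamiltonian system which conserves mass, together with a free rotation of the remaining modes. It therefore has a global flow $\Phi^N_t$, and this flow preserves $\nu_N$.

\begin{theorem}\label{T:main}
Let $\Omega$ and $W$ be as above. For every $T>0$ and $\sigma>\frac12$, the paths $t\mapsto\Phi^N_tu_0$ converge in $C([-T,T];H^{-\sigma})$, in $\nu$-probability, as $N\to\infty$. The limit $t\mapsto\Phi_tu_0$ solves \eqref{H} for $\nu$-almost every $u_0$. Each $\Phi_t$ preserves $\nu$, and for all $s,t\in\R$ we have $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere.
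\end{theorem}

In particular, almost every solution returns arbitrarily close to its initial value in $H^{-\sigma}$, at arbitrarily large times.

\begin{theorem}\label{T:uniq}
Let $u$ be a random solution of \eqref{H} with paths in $C(\R;H^{-5/8})$, defined on any probability space. Suppose that the law of $u(t)$ has a density with respect to $\mu$ which is bounded in $L^2(\mu)$, locally uniformly in $t$. Then almost surely $u(t)=\Phi_tu(0)$ for all $t$.
\end{theorem}

Thus every solution with law $\nu$ at all times is a deterministic function of its initial value.

\begin{remark}\rm
The Coulomb singularity is the endpoint of our argument, and it is reached with only a double logarithm to spare. On $\T^3$, \cite{DNYH} treats more singular interactions than we do. We do not treat the local cubic equation in dimension three.
\end{remark}

\subsection{Ingredients of the proof}

A solution of \eqref{H} solves a linear equation with the real potential $\phi$. So it is enough to show that the density $\vr$ depends on $\phi$ in an almost Lipschitz way. The modes of frequency $K$ carry mass $K$, and hence the obvious Lipschitz constant of their density is $K$. We must replace $K$ by a constant on average, without any information on the spacing of the eigenvalues.

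The difference of two densities is a quadratic form in the solution, with coefficients built from linear propagators. We write it as a trace plus a centered part.

The trace is a commutator with the covariance $G$. Such commutators belong to the weak trace class, so the trace is only logarithmically large.

For the centered part, the difficulty is that the propagators depend on the solution. The random averaging operators of \cite{DNY2}, and their resonant version in \cite{FW}, keep the two independent by an induction on frequencies. We instead take a supremum over all potentials and pay for it by metric entropy. Since the law of the solution is controlled at every time, we may regard the solution at any time we like as the underlying Gaussian variable. A good choice of this time makes the entropy cost affordable.

Combining invariance of the measure with a Gronwall inequality that loses a logarithm is an idea of Bourgain and Bulut \cite{BB2,BB3}. Our loss is $\log\cdot\log\log$, and we conclude by an Osgood iteration in the spirit of Yudovich \cite{Y}.

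Section \ref{S:pre} collects the tools and proves Proposition \ref{P:meas}. Section \ref{S:out} deduces both theorems from an a priori estimate, Proposition \ref{P:apriori}. Sections \ref{S:tr} and \ref{S:fl} bound the trace and the centered part, and Section \ref{S:end} completes the proof.

\section{Preliminary}\label{S:pre}

\subsection{Notation}

The letters $K,L,N,\Ld,q,r$ denote dyadic numbers, at least $1$. We write $\Pi_K=P_K-P_{K/2}$, with $P_{1/2}=0$. An unlabelled norm is the $L^2$ norm or the operator norm on $L^2$. Inner products are linear in the first variable, and $s_n(X)$ is the $n$-th singular value of $X$. For $\ld\ge1$ we set
\[
\|h\|_{\sigma,\ld}=\|(A+\ld^2)^{\sigma/2}h\|,\qquad \ell(q)=12+\log_2q,\qquad \eta=\tfrac1{100}.
\]
For a function $h$ on $M$, let $h=\sum_qh_q$ be a smooth Littlewood--Paley decomposition with respect to $1-\Delta_M$, and let $h_{\le q}$ be its partial sums. Let $E_q$ be the real span of the eigenfunctions of $1-\Delta_M$ with eigenvalue at most $4q^2$. Thus $h_q\in E_q$ for real $h$.

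\subsection{Eigenfunction estimates}

We use standard facts on the closed manifold $M$; see \cite{BGT}. Smooth spectral cutoffs at frequency $q$ have kernels $O(q^3(1+q\,d(x,y))^{-4})$. We have $\dim E_q\les q^3$ and $\|Wh_q\|_{L^p}\les q^{-2}\|h_q\|_{L^p}$. For $c\in E_q$ and $2\le p\le p'\le\infty$, Bernstein's inequalities hold uniformly in the exponents:
\[
\|c\|_{L^{p'}}\les q^{3/p-3/p'}\|c\|_{L^p},\qquad \|\nabla c\|_{L^p}\les q\|c\|_{L^p},\qquad \|\Delta c\|_{L^p}\les q^2\|c\|_{L^p}.
\]

The Dirichlet heat kernel of $\Omega$ is dominated by the heat kernel of $M$. Hence
\begin{equation}\label{ker}
P_K(x,x)\les K^3,\qquad 0\le(A+\ld^2)^{-1}(x,y)\les\frac{e^{-c\ld d(x,y)}}{d(x,y)}\quad(\ld\ge0).
\end{equation}
This is all that we need to know about $\Omega$. It gives $\operatorname{rank}P_K\les K^3$ and $s_n(A^{-\sigma/2})\les n^{-\sigma/3}$ for $\sigma\ge0$. For a multiplication operator $h$, it also gives
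\begin{equation}\label{hs}
\|hP_K\|_{\HS}\les K^{\frac32}\|h\|,\qquad
\|h(A+K^2)^{-1}\|_{\HS}+\|G^{\frac12}h(A+K^2)^{-\frac12}\|_{\HS}\les K^{-\frac12}\|h\| .
\end{equation}
For the last term, apply Schur's test to the product of the two resolvent kernels.

For a function $y$ and an integer $\ell\ge12$ put
\[
|y|_{K,\ell}=\sum_{j=-1}^1K^{-2j}\|A^j\Pi_Ky\|_{L^\ell}.
\]

\begin{lemma}\label{L:prod}
Let $c\in E_q$ and $\ld\ge1$. Then
\begin{align}
\|ch\|_{\sigma,\ld}&\les(1+q/\ld)^{|\sigma|}\|c\|_{L^\infty}\|h\|_{\sigma,\ld},&&|\sigma|\le2,\label{mult}\\
\|c\,\Pi_Ky\|_{\sigma,\ld}&\les(K+\ld)^\sigma\|c\|\,|y|_{K,\ell(q)},&&|\sigma|\le1,\quad \ld\ge q.\label{prod}
\end{align}
\end{lemma}

\begin{proof}
For $h\in D(A)$ we have $ch\in D(A)$ and
\begin{equation}\label{leib}
A(ch)=cAh-2\nabla c\cdot\nabla h-h\Delta c .
\end{equation}
This gives \eqref{mult} for $\sigma=2$. The other cases follow by duality and interpolation.

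Let $\ell=\ell(q)$. Since $q^{3/\ell}\les1$, H\"older's and Bernstein's inequalities give
\[
\|ch\|+q^{-1}\|h\nabla c\|+q^{-2}\|h\Delta c\|\les\|c\|\,\|h\|_{L^\ell}.
\]
Take $h=\Pi_Ky$. This proves \eqref{prod} for $\sigma=0$. The case $\sigma=1$ follows from the identity $\|A^{1/2}(ch)\|^2=\operatorname{Re}\ip{ch,cAh}+\|h\nabla c\|^2$.

We also prove \eqref{prod} for $\sigma=-2$. If $K\le\ld$, it follows from the case $\sigma=0$. If $K>\ld$, write $\ip{ch,g}=\ip{Gh,A(cg)}$. By \eqref{leib}, this is $O(\|c\|\,\|Gh\|_{L^\ell}\|g\|_{2,\ld})$. Interpolation in $\sigma$ finishes the proof.
\end{proof}

\subsection{Propagators}

For a real function $\phi$ on $M$ let
\[
\pp(\phi)=\sup_rr^{1-\eta}\|\phi_r\|_{L^\infty},\qquad \|\phi\|_*=\sum_rr^{3/4}\|\phi_r\|_{L^\infty}\les\pp(\phi).
\]
Suppose that $\int_0^T\pp(\phi(t))\,dt\le R$. Let $U(t,s)$, for $s,t\in[0,T]$, be the unitary propagator of $A+P_N\phi(t)P_N$. A \emph{transfer operator} is a product of a bounded number of such propagators and of projections $P_K$. Different factors may have different $\phi$ and $N$. If $Y$ is a transfer operator, $Y^{\le r}$ is obtained from it by replacing each $\phi$ by $\phi_{\le r}$. In estimates that involve transfer operators, constants may depend on $R$.

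\begin{lemma}\label{L:prop}
A transfer operator $Y$ is bounded in the norms $\|\cdot\|_{\sigma,\ld}$ for $|\sigma|\le\frac34$, uniformly in $\ld$. Moreover, $\|Y-Y^{\le r}\|\les r^{-1+\eta}$, and
\begin{equation}\label{weyl}
\|bYP_K\|_{\HS}\les K^{3/2}\|b\|\qquad\text{for }b\in E_q,\ q\le K .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mult}, multiplication by $\phi$ has norm $O(\|\phi\|_*)$ in these norms. The first two claims follow from the Duhamel formula and Gronwall's inequality.

Take $r\sim K^{7/4}$. Then $\sum_{r'\le r}(r')^{-1+\eta}(1+r'/K)^2\les1$, so $Y^{\le r}$ is bounded in $\|\cdot\|_{2,K}$. By \eqref{hs}, $Y^{\le r}$ satisfies \eqref{weyl}. Finally $\|Y-Y^{\le r}\|\les K^{-3/2}$, so the difference contributes at most $\|b\|_{L^\infty}K^{-3/2}\|P_K\|_{\HS}\les K^{3/2}\|b\|$.
\end{proof}

\subsection{Counting estimates}

By comparison of volumes, the unit ball of any norm on $E_q$ has a $\frac12$-net with at most $e^{Cq^3}$ points. The supremum of a form that is linear in $m$ variables, over unit balls, is at most $2^m$ times its maximum over such nets. We also need coarser nets.

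\begin{lemma}\label{L:net}
Let $p\in\{2,8\}$ and $\tau\ge1$. The unit $L^p$ ball of $E_q$ contains a set $\mathcal C_\tau$ such that $\log|\mathcal C_\tau|\les q^3\tau^{-p}\log(2\tau)$ and every point of the ball is within $L^\infty$ distance $\tau$ of $\mathcal C_\tau$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset M$ be a maximal $(\eps/q)$-separated set, with $\eps$ small and fixed. Then $|\mathcal N|\les q^3$, and $\|c\|_{L^\infty}\le2\max_{\mathcal N}|c|$ for $c\in E_q$. The kernel bound for a smooth cutoff equal to the identity on $E_q$ gives $\sum_{x\in\mathcal N}|c(x)|^p\les q^3\|c\|_{L^p}^p$.

Given $c$ in the ball, round $4c(x)/\tau$ towards zero to an integer $k_x$. Then $\sum_x|k_x|\le\sum_x|k_x|^p\les q^3\tau^{-p}$. There are at most $\exp(Cq^3\tau^{-p}\log(2\tau))$ such integer vectors. Two functions with the same vector differ by at most $\tau$ in $L^\infty$. Choose one function for each vector that occurs.
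\end{proof}

\subsection{Probabilistic lemmas}

If $y$ has law $\mu$ and $X$ has finite rank, then $\ip{Xy,y}$ has mean $\tr(XG)$ and variance $\|G^{1/2}XG^{1/2}\|_{\HS}^2$. We use hypercontractivity in the following form \cite{J}: a polynomial of degree $k$ in Gaussian variables, with values in a Hilbert space, has $L^p$ norm at most $(p-1)^{k/2}$ times its $L^2$ norm, for $p\ge2$.

\begin{lemma}\label{L:static}
For fixed $2\le p<\infty$ and $L\le N\le\infty$,
\begin{equation}\label{dens}
\big\|\|(\vr_N)_q\|_{L^p}\big\|_{L^p(\mu)}\les q,\qquad
\big\|\|(\vr_N-\vr_L)_q\|\big\|_{L^p(\mu)}\les(q^3/L)^{1/2}.
\end{equation}
Uniformly in $p\ge2$, $K$ and $\ell\ge12$,
\begin{equation}\label{shell}
\big\||y|_{K,\ell}\big\|_{L^p(\mu)}\les K^{1/2}\big(\sqrt\ell+\sqrt p\,K^{-3/\ell}\big).
\end{equation}
The variables $\pp(W\vr_N)$ and $\KK(y)=\sup_{K,\ell}(K\ell)^{-1/2}|y|_{K,\ell}$ have finite moments of all orders under $\mu$, uniformly in $N$.
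\end{lemma}

\begin{proof}
Fix $x$, and let $k$ be the kernel of the $q$-th Littlewood--Paley projection at $x$. The variance of $(\vr_N)_q(x)$ is at most $\iint|k(z)||k(z')|G(z,z')^2\les q^2$, by \eqref{ker}. By \eqref{hs}, the variance of $\ip{\vr_N-\vr_L,h}$ is $O(\|h\|^2/L)$. Sum this over an orthonormal basis of $E_q$. Hypercontractivity now gives \eqref{dens}, and in particular $\vr_N$ converges. The first bound in \eqref{dens} with $p$ large, and Bernstein's inequality, give the claim on $\pp$.

The field $K^{-2j}A^j\Pi_Ky$ has pointwise variance $O(K)$, so $\E|y|_{K,\ell}\les(K\ell)^{1/2}$. As a function of $(g_n)\in\ell^2$, $|y|_{K,\ell}$ has Lipschitz constant $O(K^{1/2-3/\ell})$. Gaussian concentration gives \eqref{shell}. It also shows that $(K\ell)^{-1/2}|y|_{K,\ell}$ exceeds $C+\tau$ with probability at most $\exp(-c\tau^2\ell K^{6/\ell})$. Since $\ell K^{6/\ell}\ge\ell+6\log K$, a union bound controls $\KK$.
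\end{proof}

\begin{proof}[Proof of Proposition \ref{P:meas}]
Only the densities remain to be treated. Write $\mathcal V_N=\sum_q\mathcal V_N^q$ with $\mathcal V_N^q=\frac12\ip{\vr_N,W(\vr_N)_q}$. By \eqref{dens} and $\E\|\vr_N\|^2\les N^2$, we have $\E\mathcal V_N\les\log(2N)$. Also $\|\mathcal V_N^q-\mathcal V_L^q\|_{L^2(\mu)}\les(q/L)^{1/2}$ for $L\le N$.

With $\phi=W\vr_N$, the gradient of $\mathcal V^q_N$ in the variables $g_n$ has size
\[
\les\|\phi_qP_Nu\|_{H^{-1}}\les q^{5/8-1+\eta}\,\pp(\phi)\|u\|_{H^{-5/8}} .
\]
By the Gaussian Poincar\'e inequality, $\mathcal V_N^q$ has standard deviation $O(q^{-1/3})$. Splitting the sum at $q=L^{1/2}$, we find that $\mathcal V_N-\E\mathcal V_N$ is Cauchy in $L^2(\mu)$ with rate $L^{-1/6}$.

We conclude by Nelson's argument. Since $\mathcal V_L\ge0$, hypercontractivity gives
\[
\mu\big(\mathcal V_N-\E\mathcal V_N<-C\log(2L)-1\big)\les\exp(-cL^{1/12})
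\]
for all $L$ and $N$; the event is empty if $L\ge N$. So the variables $e^{-(\mathcal V_N-\E\mathcal V_N)}$ are bounded in every $L^p(\mu)$. They converge in probability to a positive limit, and the proposition follows.
\end{proof}

The first part of the next lemma is the classical Gaussian decoupling inequality; see \cite{dlPG}.

\begin{lemma}\label{L:dec}
Let $p\ge2$, and let $y,\xi$ be independent with law $\mu$.

\textup{(i)} For any separable family of finite rank operators $X$ for which the pairings are defined,
\[
\Big\|\sup_X|\ip{Xy,y}-\tr(XG)|\Big\|_{L^p}\le2\Big\|\sup_X|\ip{X\xi,y}|\Big\|_{L^p}.
\]

\textup{(ii)} If $\mathcal X\subset H^{3/4}$ has at most $e^n$ elements, $n\ge1$, then for every $\ld\ge1$,
\[
\Big\|\max_{x\in\mathcal X}|\ip{x,y}|\Big\|_{L^p}\les(\ld+n^{1/3})(n^{1/6}+\sqrt p)\max_{x\in\mathcal X}\|x\|_{-1,\ld}.
\]
\end{lemma}

\begin{proof}
(i) By Jensen's inequality we may replace $\tr(XG)$ by $\ip{X\xi,\xi}$. Substitute the independent pair $(y\pm\xi)/\sqrt2$ for $(y,\xi)$. The difference of the two quadratic forms becomes $\ip{X\xi,y}+\ip{Xy,\xi}$.

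(ii) Take $K\sim n^{1/3}$. We have $|\ip{x,P_Ky}|\les(\ld+K)\|x\|_{-1,\ld}\|P_Ky\|$, and $\|P_Ky\|$ has $L^p$ norm $O(K^{1/2}+\sqrt p)$. The variable $\ip{x,(1-P_K)y}$ is Gaussian, with standard deviation $O(K^{-1}(\ld+K)\|x\|_{-1,\ld})$. Taking the maximum of $e^n$ such variables costs a factor $O(\sqrt n+\sqrt p)$.
\end{proof}

\section{Outline of the proof}\label{S:out}

\subsection{Reformulation}

We work on $[0,T]$; negative times are handled in the same way. Let $(\Theta,\PP)$ be a finite measure space. A random solution $u$ of \eqref{HN}, with paths in $C([0,T];H^{-5/8})$, is called \emph{$S$-admissible at level $N$} if for every $t$ the law of $u(t)$ has a density with respect to $\mu$ whose $L^2(\mu)$ norm is at most $S$. In that case
\begin{equation}\label{transf}
\|F(u(t))\|_{L^p(\PP)}\le S^{1/p}\|F\|_{L^{2p}(\mu)}
\end{equation}
for every measurable $F$. Both theorems follow from a stability statement.

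\begin{proposition}\label{P:stab}
Given $T,S,\eps>0$, there is $N_0$ with the following property. Let $u,u'$ be $S$-admissible at levels $N,N'\in[N_0,\infty]$, with potentials $\phi,\phi'$ and with $u(0)=u'(0)$. Then
\[
\PP\Big(\sup_{[0,T]}\|u-u'\|_{H^{-3/4}}+\int_0^T\|\phi-\phi'\|_*\,dt>\eps\Big)<\eps .
\]
\end{proposition}

\subsection{The a priori estimates}

Fix $u,u'$ as in Proposition \ref{P:stab}, and let $u_0$ be their common initial value. Put
\[
f(t)=1+\pp(\phi(t))+\pp(\phi'(t))+\KK(u(t))+\KK(u'(t)),
\]
\[
\Theta_R=\Big\{\|u_0\|_{H^{-5/8}}\le R,\ \int_0^Tf^2\,dt\le R\Big\}.
\]
By Lemma \ref{L:static} and \eqref{transf}, $\PP(\Theta_R^c)\to0$ as $R\to\infty$, uniformly in $u,u'$. From now on constants may depend on $T,S,R$, but not on $N,N'$. We measure the difference of the solutions by
\[
d_q(t)=q^{-1}\big\|\big(\vr_N(u(t))-\vr_{N'}(u'(t))\big)_q\big\|,\qquad D_\Ld(t)=\Big(\sum_{q\le\Ld^{64}}d_q(t)^2\Big)^{1/2}.
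\]
Note that $\|(\phi-\phi')_q\|\les d_q/q$, and that $\|d_q(t)\|_{L^p(\PP)}\les1$ for each fixed $p$.

\begin{proposition}\label{P:apriori}
Let $\Ld$ be large and $N,N'\ge\Ld^{2080}$. On $\Theta_R$, for almost every $t\in[0,T]$,
\begin{equation}\label{apriori}
D_\Ld(t)\le e(t)+\int_0^t\big(\omega f(t)f(s)+\kappa(t,s)\big)D_\Ld(s)\,ds .
\end{equation}
Here $\omega,\kappa,e$ are nonnegative and random, and for an absolute constant $c_0>0$,
\[
\omega\les\log\Ld\,\log\log\Ld+\omega_1,\qquad \|\omega_1\|_{L^2(\Theta_R)}\les\log\Ld,
\]
\[
\|\kappa\|_{L^2(\Theta_R\times[0,T]^2)}\les1,\qquad \|e\|_{L^1(\Theta_R;L^2_t)}\les\Ld^{-c_0}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{P:stab} assuming Proposition \ref{P:apriori}}

Let $\Ld_j=2^{2^j}$, and let $J$ be the largest integer with $\Ld_J^{2080}\le N_0$. Fix $R$ with $\PP(\Theta_R^c)<\eps/2$. We apply Proposition \ref{P:apriori} with $\Ld=\Ld_j$ for $j_0\le j\le J$, and add a subscript $j$ to the resulting quantities. By Chebyshev's inequality we can choose $R_1$ and $j_0$, independent of $N_0$, such that outside a further set of measure $\eps/2$,
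\[
\omega_j\le\bar\omega_j:=R_1j2^j,\qquad \|\kappa_j\|_{L^2_{t,s}}\le R_1j,\qquad \|e_j\|_{L^2_t}^2\le\Ld_j^{-c_0}\qquad(j_0\le j\le J).
\]
The rest of the argument is deterministic. Set
\[
I_j(t)=\int_0^tfD_j\,ds,\qquad \mathcal E_j(t)=\bar\omega_jI_j(t)^2+\int_0^tD_j^2\,ds .
\]
Then $\mathcal E_{j-1}\le\mathcal E_j$ and $\mathcal E_j'\le\bar\omega_j^2f^2I_j^2+2D_j^2$. Inserting \eqref{apriori}, we get
\[
\mathcal E_j'\le C\big(\bar\omega_jf^2+\|\kappa_j(t,\cdot)\|_{L^2}^2\big)\mathcal E_j+Ce_j^2 .
\]
Suppose that $\mathcal E_j(t_j)\le\Ld_j^{-c_0}$, and let $t_{j-1}\le T$ be the largest time with $\int_{t_j}^{t_{j-1}}f^2\le\gamma/j$. If $\gamma=\gamma(R_1)$ is small and $j$ is large, Gronwall's inequality gives
\[
\mathcal E_{j-1}(t_{j-1})\le C\Ld_j^{-c_0}\exp\big(CR_1\gamma2^j+CR_1^2j^2\big)\le\Ld_j^{-c_0/2}=\Ld_{j-1}^{-c_0}.
\]
Start from $t_J=0$. Since $\int_0^Tf^2\le R$ and $\sum1/j$ diverges, we reach the time $T$ at an index $j_*\ge cJ$, where $c=c(R,\gamma)>0$. Thus $\int_0^TD_{j_*}^2\le\Ld_{j_*}^{-c_0}$, and $j_*\to\infty$ as $N_0\to\infty$.

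For $r_0\le\Ld_{j_*}$, Bernstein's inequality gives $\|\phi-\phi'\|_*\les r_0^{2}D_{j_*}+r_0^{-1/5}f$. So $\int_0^T\|\phi-\phi'\|_*\,dt$ is as small as we wish when $N_0$ is large. Finally,
\[
\|P_N\phi P_N-P_{N'}\phi'P_{N'}\|_{H^{-5/8}\to H^{-3/4}}\les\|\phi-\phi'\|_*+N_0^{-1/8}f .
\]
The Duhamel formula and Lemma \ref{L:prop} then control $u-u'$. \qed

\subsection{Proof of Theorems \ref{T:main} and \ref{T:uniq}}

Let $u_N(t)=\Phi_t^Nu_0$ and $\Gamma_N=d\nu_N/d\mu$. Give the space of initial data the measure $\PP=\min(\Gamma_N,\Gamma_{N'})\mu$. Since $\nu_N$ and $\nu_{N'}$ are invariant, $u_N$ and $u_{N'}$ are $S$-admissible with $S=\sup_N\|\Gamma_N\|_{L^2(\mu)}$. For any event $B$ and any $\tau>0$,
\[
\mu(B)\le\mu\big(\min(\Gamma_N,\Gamma_{N'})<\tau\big)+\PP(B)/\tau .
\]
By Proposition \ref{P:meas}, the first term is small for small $\tau$, uniformly in $N,N'$.

Proposition \ref{P:stab} now shows that $u_N$ and its potential $\phi_N$ are Cauchy in probability. Their limits $u=\Phi_tu_0$ and $\phi$ satisfy $i\partial_tu=Au+\phi u$. By Lemma \ref{L:prop}, $u_N$ is bounded in probability in $C([-T,T];H^{-\sigma})$ for $\frac12<\sigma\le\frac34$. Interpolation gives convergence for every $\sigma>\frac12$.

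For $F$ bounded and continuous, let $N\to\infty$ in $\int F(\Phi_t^Nu_0)\Gamma_N\,d\mu=\int F\,\Gamma_N\,d\mu$. This proves that $\nu$ is invariant. For fixed $q$ and $L$, we have $(\vr_L(u_N(t)))_q\to(\vr_L(u(t)))_q$. By invariance and \eqref{dens}, the errors $(\vr_N-\vr_L)_q(u_N(t))$ and $(\vr_\infty-\vr_L)_q(u(t))$ are small in probability for large $L$, uniformly in $N\ge L$. Hence $\phi=W\vr_\infty(u)$, and $u$ solves \eqref{H}.

Proposition \ref{P:stab} with $N=N'=\infty$ says that two admissible solutions of \eqref{H} with the same initial value coincide. Applied to $t\mapsto\Phi_{t+s}u_0$ and $t\mapsto\Phi_t(\Phi_su_0)$, this gives the group property.

For Theorem \ref{T:uniq}, let $h$ be the density of the law of $u(0)$ with respect to $\nu$. On the event $\{h(u(0))\le n\}$, both $u(t)$ and $\Phi_tu(0)$ are admissible, so they coincide. Let $n\to\infty$. \qed

\section{The decomposition and the trace estimates}\label{S:tr}

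In the rest of the paper we prove Proposition \ref{P:apriori}, working on $\Theta_R$. Fix an output frequency $q\le\Ld^{64}$ and set
\[
L=q\Ld,\qquad L_1=L^{32}\le\min(N,N').
\]
Let $U,U'$ be the propagators of $A+V$ and $A+V'$, where $V=P_N\phi P_N$ and $V'=P_{N'}\phi'P_{N'}$. Then $u(t)=U(t,0)u_0$ and $u'(t)=U'(t,0)u_0$. A superscript $\sharp$ stands for either the primed or the unprimed object. Throughout,
\begin{equation}\label{norm}
a\in E_q,\quad\|a\|\le q^{-1},\qquad c\in E_{\tq},\quad\|c\|\le\tq^{-1},\qquad\tq\le L_1 .
\end{equation}
We write $\hat a=P_LaP_L$, and $\hat h=P_{L_1}hP_{L_1}$ for any other function $h$.

\subsection{Commutators with the covariance}

\begin{lemma}\label{L:comm}
Let $h$ be a Lipschitz function on $M$. Let $Y_1,Y_2,Y_3$ be transfer operators such that each product below contains the factor $P_L$. Then
\begin{align}
|\tr([h,G]X)|&\les\|\nabla h\|_{L^\infty}\|X\|\log L\qquad\text{if }\operatorname{rank}X\les L^3,\label{c0}\\
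|\tr([h,G]Y_1aY_2)|&\les\|\nabla h\|\,q^{-1/4}\log L,\label{c1}\\
|\tr([h,G]Y_1aY_2cY_3)|&\les\|\nabla h\|_{L^\infty}(q\tq)^{-1/4}\log L .\label{c2}
\end{align}
Moreover, for any real $\psi$,
\begin{equation}\label{c3}
|\tr([\psi,G]Y_1aY_2cY_3)|\les\pp(\psi)(q\tq)^{-1/5}\log L .
\end{equation}
The bounds \eqref{c2} and \eqref{c3} also hold with $a$ and $c$ interchanged.
\end{lemma}

\begin{proof}
Let $\mathcal D=\nabla G^{1/2}$, so that $\|\mathcal D\|\le1$. Computing with the quadratic form of $A$, we find
\begin{equation}\label{cid}
[h,G]=G^{1/2}\mathcal D^*(\nabla h)G-G(\nabla h)\cdot\mathcal DG^{1/2}.
\end{equation}
We use the inequality $s_{2n}(XX')\le s_n(X)s_n(X')$. We also use that an operator with rank $O(L^3)$ and $s_n\les1/n$ has trace $O(\log L)$. Since $s_n(G^{1/2})\les n^{-1/3}$ and $s_n(G)\les n^{-2/3}$, \eqref{c0} follows.

Next we need two estimates of Cwikel type \cite{C}:
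\begin{equation}\label{cw}
s_n(gG)\les n^{-2/3}\|g\|,\qquad s_n(aA^{-3/8})\les n^{-1/4}\big(\|a\|\,\|a\|_{L^\infty}\big)^{1/2}\les(nq)^{-1/4}.
\end{equation}
For the first, remove $gGP_K$ with $K\sim n^{1/3}$. The rest has Hilbert--Schmidt norm $O(K^{-1/2}\|g\|)$ by \eqref{hs}. For the second, the frequencies up to $K$ have Hilbert--Schmidt norm $O(K^{3/4}\|a\|)$, and the others have operator norm at most $K^{-3/4}\|a\|_{L^\infty}$. So $s_n\les n^{-1/2}K^{3/4}\|a\|+K^{-3/4}\|a\|_{L^\infty}$ for every real $K>0$. Optimize in $K$.

For a transfer operator $Y$, the operator $A^{3/8}YA^{-3/8}$ is bounded. Therefore
\[
s_n(aYG^{1/2})\les n^{-1/3}q^{-1/4},\qquad s_n(aYG)\les n^{-2/3}q^{-1/4}.
\]
The same bounds hold for the adjoints, and for $c$ with $\tq$ in place of $q$. Insert \eqref{cid} in the traces and use cyclicity. In \eqref{c1}, group $G$ with $\nabla h$ and $G^{1/2}$ with $a$. In \eqref{c2}, group one of $G,G^{1/2}$ with $a$ and the other with $c$. In both cases the singular values of the product are $O(1/n)$ times the stated factor. This proves \eqref{c1} and \eqref{c2}.

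For \eqref{c3}, assume $\pp(\psi)=1$ and let $B=Y_1aY_2cY_3$. By \eqref{c2}, the pieces $\psi_r$ with $r\le(q\tq)^2$ contribute $O((q\tq)^{2\eta-1/4}\log L)$ in total. For larger $r$, write
\[
\tr([\psi_r,G]B)=\tr\big([\psi_r,G](B-B^{\le r})\big)+\tr\big(\psi_r[G,B^{\le r}]\big),
\]
where $B^{\le r}$ is built from the $Y_i^{\le r}$. By \eqref{c0} and Lemma \ref{L:prop}, the first term is $O(r^{-1+2\eta}(q\tq)^{1/2}\log L)$.

In the second term, expand the commutator by the Leibniz rule. The projections commute with $G$. For a propagator with potential $V$,
\begin{equation}\label{UG}
U(s,t)GU(t,s)-G=i\int_s^tU(s,\tau)[V(\tau),G]U(\tau,s)\,d\tau,\qquad[V,G]=P_N[\phi,G]P_N .
\end{equation}
So each resulting term contains one commutator of $G$ with $a$, $c$ or $\phi^\sharp_{\le r}(\tau)$. By \eqref{c0}, the second term is $O(r^{-1+2\eta}(q\tq)^{3/2}\log L)$. The sum over $r>(q\tq)^2$ is $O((q\tq)^{-1/5}\log L)$.
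\end{proof}

\subsection{The decomposition}

For $s\le t$ define
\[
X^\sharp_c=U^\sharp(0,t)\,\hat a\,U(t,s)\,\hat c\,U'(s,0),\qquad
\mathcal Q(a,c;t,s)=\sum_\sharp\operatorname{Im}\big(\ip{X_c^\sharp u_0,u_0}-\tr(X_c^\sharp G)\big).
\]
This is real-linear in $c$.

\begin{lemma}\label{L:decomp}
With $\psi=\phi-\phi'$,
\begin{align*}
\big|\ip{\vr_L(u(t))-\vr_L(u'(t)),a}\big|\les{}&L^{-1}+\int_0^t\sum_{\tq\le L_1}|\mathcal Q(a,\psi_{\tq}(s);t,s)|\,ds\\
&+\log L\int_0^t\Big(q^{-\frac14}\Big(\sum_{\tq\le L_1}d_{\tq}^2\Big)^{\frac12}+\sum_{\tq\le L_1}(q\tq)^{-\frac15}d_{\tq}\Big)ds .
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal W=V-V'$. The Duhamel formula gives $u(t)-u'(t)=-i\int_0^tU(t,s)\mathcal W(s)u'(s)\,ds$. Hence
\begin{equation}\label{pol}
\ip{\hat au(t),u(t)}-\ip{\hat au'(t),u'(t)}=\int_0^t\sum_\sharp\operatorname{Im}\ip{\hat aU(t,s)\mathcal W(s)U'(s,0)u_0,U^\sharp(t,0)u_0}\,ds .
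\end{equation}
The left side is the quantity to be bounded.

Keep the propagators fixed. Then \eqref{pol} holds for every vector in place of $u_0$, and we may average it over an independent copy of $\mu$. Put $a_s=U(s,t)\hat aU(t,s)$. Differentiating $U'(0,s)a_sU'(s,0)$ in $s$, we see that the average equals
\begin{equation}\label{avg}
i\int_0^t\tr\big(U'(s,0)GU'(0,s)\,[\mathcal W(s),a_s]\big)\,ds .
\end{equation}
Add \eqref{avg} to the right side of \eqref{pol}, and subtract the average of that right side.

Let $h=\psi_{\le L_1}(s)$. In all three terms we replace $\mathcal W$ by $\hat h$. By \eqref{mult},
\[
\|\mathcal W-\hat h\|_{H^{-5/8}\to H^{-3/4}}\les L_1^{-1/8}f(s)=L^{-4}f(s).
\]
Moreover, $\|u_0\|_{H^{-5/8}}\le R$, and $G^{1/2}$ is Hilbert--Schmidt from $L^2$ to $H^{-5/8}$. So the error is $O(L^{3/4}L^{-4}\|a\|_{L^\infty}L^{5/8})=O(L^{-1})$.

The centered terms now give $\int\sum_{\tq}\mathcal Q(a,\psi_{\tq};t,s)\,ds$. In \eqref{avg}, replace $U'(s,0)GU'(0,s)$ by $G$. By \eqref{UG} and \eqref{c3}, this costs $O(\log L\sum_{\tq}(q\tq)^{-1/5}d_{\tq})$. What remains is $\tr(G[\hat h,a_s])=\tr([G,h]P_{L_1}a_sP_{L_1})$. We bound it by \eqref{c1}, using $\|\nabla h\|^2\les\sum_{\tq\le L_1}d_{\tq}^2$.
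\end{proof}

\section{The centered term}\label{S:fl}

Let $q_+=\max(q,\tq)$, $q_-=\min(q,\tq)$ and $\ell_\pm=\ell(q_\pm)$. We call the pair $(q,\tq)$ \emph{unbalanced} if $q_-\le\ell_+^{200}$. Define
\[
F_r(t)=r\|\phi_r(t)\|_{L^8}+r\|\phi'_r(t)\|_{L^8}+f(t),\qquad
\omega_1=\sum_r\min\big(1,(\Ld^{2080}/r)^{1/4}\big)\int_0^TF_r\,dt .
\]
By \eqref{dens} and \eqref{transf}, $\|\omega_1\|_{L^2(\PP)}\les\log\Ld$.

\begin{proposition}\label{P:block}
On $\Theta_R$, uniformly in $a,c$ satisfying \eqref{norm},
\[
|\mathcal Q(a,c;t,s)|\les f(t)f(s)\Big(\mathbf 1_{\mathrm{unbalanced}}\,(\ell_+\ell_-)^{\frac12}+q_+^{-\frac15}(\log\Ld+\omega_1)\Big)+\kappa_{q\tq}(t,s),
\]
where
\begin{equation}\label{kap}
\|\kappa_{q\tq}\|_{L^2(\Theta_R\times[0,T]^2)}\les q_-^{-1/80}\ell_+^{-2}.
\end{equation}
\end{proposition}

We call a term \emph{negligible} if its supremum over $a,c$ satisfies \eqref{kap}. Fix $\sharp$, and put $\delta=\frac1{20}$. Let $K_0=q_+q_-$ for an unbalanced pair. Otherwise let $K_0$ be a dyadic number with $K_0\sim q_+q_-^{1-\delta}$ and $K_0\ge q_+$.

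\subsection{Choice of the Gaussian variable}

Let $b$ be the one of $a,c$ with frequency $q_+$, taking $b=c$ if $q=\tq$, and let $b'$ be the other. Thus
\[
\|b\|\le q_+^{-1},\qquad\|b'\|\le q_-^{-1},\qquad\|b'\|_{L^\infty}\les q_-^{1/2}.
\]
We have $\ip{X_c^\sharp u_0,u_0}=\ip{\hat aU(t,s)\hat cu'(s),u^\sharp(t)}$. Let $y$ be the value of the solution that stands next to $b$ in this expression. That is, $y=u'(s)$ if $b=c$, and $y=u^\sharp(t)$ if $b=a$. Let $z$ be the other value.

Since the two solutions have the same initial value, $z=Y'y$, where $Y'$ is a product of two propagators. Up to complex conjugation, the expression equals
\[
\ip{b'YbP'y,Pz}=\ip{Xy,y},\qquad X=(Y')^*Pb'YbP' .
\]
Here $\{P,P'\}=\{P_L,P_{L_1}\}$, and $Y$ is one propagator between two projections.

Write $y=U^\flat(\tau,0)u_0$, where $U^\flat$ is $U$ or $U'$ and $\tau$ is $s$ or $t$. Then $X$ or $X^*$ equals $U^\flat(\tau,0)X_c^\sharp U^\flat(0,\tau)$. By \eqref{UG} and \eqref{c3}, replacing the centering $\tr(X^\sharp_cG)$ by the corresponding centering $\tr(XG)$ costs $O((q\tq)^{-1/5}\log L)$. This is allowed by Proposition \ref{P:block}. It remains to bound $\ip{Xy,y}-\tr(XG)$, and we split $X=XP_{K_0}+X(1-P_{K_0})$.

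\subsection{Low frequencies}

Here we bound the form and its trace separately. By Lemma \ref{L:prop} and \eqref{prod},
\begin{align*}
|\ip{XP_{K_0}y,y}|&\les\|b'Pz\|_{-3/4,K_0}\,\|bP'P_{K_0}y\|_{3/4,K_0}\\
&\les\big(\KK(z)\ell_-^{1/2}K_0^{-1/4}\|b'\|\big)\big(\KK(y)\ell_+^{1/2}K_0^{5/4}\|b\|\big).
\end{align*}
By \eqref{weyl} and \eqref{hs}, and since $q_-^{3/2}\les K_0$,
\begin{align*}
|\tr(XP_{K_0}G)|&\les\sum_{K\le K_0}K^{-2}\|b'PY'P_K\|_{\HS}\|bP_K\|_{\HS}\\
&\les\sum_{K\le K_0}K^{-1/2}(K+q_-)^{3/2}\|b\|\,\|b'\|\les K_0\|b\|\,\|b'\| .
\end{align*}
The low frequencies therefore contribute at most $Cf(t)f(s)(\ell_+\ell_-)^{1/2}K_0/(q_+q_-)$. For an unbalanced pair this is the first term in Proposition \ref{P:block}. For any other pair it is $O(f(t)f(s)\ell_+q_-^{-\delta})$, which is negligible.

\subsection{An estimate that is uniform in the potential}

A \emph{word} is a product of multiplication operators $c_i\in E_{r_i}$ and of fixed Borel functions of $A$ bounded by $1$. Let $B_1,B_2$ be words that contain $c_1,\dots,c_m$ between them, each exactly once. Set
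\begin{equation}\label{word}
\mathcal X=B_1b'B_2bP'(1-P_{K_0}),\qquad Q=\ip{\mathcal Xy,y}-\tr(\mathcal XG).
\end{equation}
The form $Q$ is real-linear in each of $b,b',c_1,\dots,c_m$. Let $Z=Z(y)$ be the supremum of $|Q|$ over
\[
\|b\|\le1,\qquad\|b'\|_{L^\infty}\le1,\qquad\|c_i\|_{L^\infty}\le1\quad(1\le i\le m).
\]
Let $\ld=\max(q_+,r_1,\dots,r_m)$ and $p=4+\log\ld$.

\begin{lemma}\label{L:unif}
We have $\|Z\|_{L^p(\mu)}\le\mathfrak b$, where
\[
\mathfrak b=C^{m+1}\ell_+^{1/2}\ld^{3/2}\min\big((\ld+K_0)^{-1/2},\,L_1^{1/4}\ld^{-3/4}\big).
\]
Suppose that $\ld=r_i$, and that $q_+$ and all the other $r_j$ are at most $\ld^{1/8}$. Then the same bound holds when the constraint on $c_i$ is relaxed to $\|c_i\|_{L^8}\le1$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:dec}(i), it suffices to bound the supremum of $|\ip{\mathcal X\xi,y}|$, with $\xi$ independent of $y$. All multipliers have frequency at most $\ld$. So Lemma \ref{L:prod} gives
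\[
\|\mathcal X\xi\|_{-1,\ld}\le C^{m+1}\Xi,\qquad\Xi=\sum_{K_0<K\le L_1}\frac{|\xi|_{K,\ell_+}}{K+\ld}.
\]
We have $\sqrt p\,\ld^{-3/\ell_+}\les\ell_+^{1/2}$ and $K^{-3/\ell_+}\le\ld^{-3/\ell_+}(1+\ld/K)^{1/4}$. Hence \eqref{shell} yields
\[
\|\Xi\|_{L^p}\les\ell_+^{1/2}\sum_{K_0<K\le L_1}\frac{K^{1/4}}{(K+\ld)^{3/4}}\les\ell_+^{1/2}\min\big((\ld+K_0)^{-1/2},\,L_1^{1/4}\ld^{-3/4}\big).
\]
Replace each of the $m+2$ unit balls by a $\frac12$-net. For fixed $\xi$, this leaves $e^n$ vectors $\mathcal X\xi$, with $n\les(m+2)\ld^3$. By Lemma \ref{L:dec}(ii), the $L^p$ norm in $y$ is at most $C^{m+1}\ld^{3/2}\Xi$. This proves the first claim.

For the second claim, choose $J$ with $2^J\sim\ld^{3/8}$ and $\|c_i\|_{L^\infty}\le2^J$. For $0\le j<J$, let $\pi_jc_i\in\mathcal C_{2^j}$ be an approximation given by Lemma \ref{L:net} with exponent $8$. Put $\pi_Jc_i=0$. Then
\[
c_i=(c_i-\pi_0c_i)+\sum_{j=1}^J(\pi_{j-1}c_i-\pi_jc_i).
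\]
The first term lies in the unit ball of $L^\infty$, so the first claim applies to it. The $j$-th term has $L^\infty$ norm at most $2^{j+1}$, and it ranges over a set of at most $\exp(C\ld^32^{-7j})$ functions. The nets for the other variables have at most $\exp(C(m+2)\ld^{3/8})$ elements in all. By Lemma \ref{L:dec}(ii), these terms contribute at most
\[
C^{m+1}\Xi\sum_{j\le J}2^j\ld\big(\ld^{1/2}2^{-7j/6}+\ld^{1/16}+\sqrt p\big)\les C^{m+1}\ld^{3/2}\Xi.\qedhere
\]
\end{proof}

Since $p=4+\log\ld$, Lemma \ref{L:unif} implies
\begin{equation}\label{excess}
Z\le3\mathfrak b+Z^{\mathrm{ex}},\qquad Z^{\mathrm{ex}}=Z\,\mathbf 1_{Z>3\mathfrak b},\qquad\|Z^{\mathrm{ex}}\|_{L^4(\mu)}\le\mathfrak b\,\ld^{-1/4}.
\end{equation}

\subsection{High frequencies}

Expand the three propagators in $X(1-P_{K_0})$ in Dyson series, and decompose each potential dyadically. The series converge in operator norm on $H^{3/4}$. We obtain a sum of time integrals of forms \eqref{word}, with $c_i=\phi^\sharp_{r_i}(t_i)$ for suitable choices of $\sharp$. In particular,
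\[
\|c_i\|_{L^\infty}\le f(t_i)r_i^{-1+\eta}.
\]
For fixed times and frequencies, the functions of $A$ in the words are deterministic: they are products of free propagators and projections. So $Z$ is a fixed function of $y$, and \eqref{transf} applies to it. No independence between $y$ and the potentials is needed, because $Z$ is a supremum over all the $c_i$.

The times range over products of three simplices. For $g\ge0$, the integral of $\prod_ig(t_i)$ over all these domains is at most $(3\int_0^Tg)^m/m!$. Thus factors $C^m$ are harmless. By the Cauchy--Schwarz inequality in the $t_i$ and by \eqref{transf}, the following rule holds. Suppose that a family of forms is bounded by $\tilde Z(y)\prod_if(t_i)$. Suppose also that the sum over $r_1,\dots,r_m$ of $\sup\|\tilde Z\|_{L^4(\mu)}$, with the supremum taken over the times, is at most $C^m\theta$. Then the total contribution of the family is $O(\theta)$ in $L^2(\Theta_R\times[0,T]^2)$.

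\subsubsection*{Case 1: $\ld>q_+$}
Let $r=r_i=\ld$, and let $\ld_2$ be the maximum of $q_+$ and the other $r_j$. If $\ld_2\le r^{1/8}$, use the second part of Lemma \ref{L:unif} and $\|c_i\|_{L^8}\le F_r(t_i)/r$. Otherwise use the first part and
\[
\|c_i\|_{L^\infty}\le f(t_i)r^{-1+\eta}\le\ld_2^{1/10}F_r(t_i)/r .
\]
In both cases, the term $3\mathfrak b$ in \eqref{excess} contributes at most
\[
C^{m+1}\ell_+^{1/2}q_+^{-1+\frac1{10}}q_-^{\frac12}\min\big(1,(L_1/r)^{\frac14}\big)F_r(t_i)\prod_{j\ne i}f(t_j)r_j^{-1+\eta+\frac1{10}} .
\]
After summation and integration this is $O(q_+^{-1/5}\omega_1)$.

For the term $Z^{\mathrm{ex}}$, use $\|c_i\|_{L^8}\les\|c_i\|_{L^\infty}\le f(t_i)r^{-1+\eta}$. The rule above applies with
\[
\theta=\ell_+^{1/2}q_+^{-1/2}\sum_rr^{\eta-1/4},
\]
so this term is negligible.

\medskip
In the remaining cases $\ld=q_+$. Lemma \ref{L:unif} then gives
\begin{equation}\label{case2}
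\mathfrak b\,\|b\|\,\|b'\|_{L^\infty}\les C^m\ell_+^{1/2}(q_+q_-/K_0)^{1/2}.
\end{equation}

\subsubsection*{Case 2: $\ld=q_+$ and the pair is unbalanced}
Here $K_0=q_+q_-$. By \eqref{case2}, the term $3\mathfrak b$ contributes $O(\ell_+^{1/2})$, which is allowed. For the term $Z^{\mathrm{ex}}$ the rule applies with $\theta=\ell_+^{1/2}q_+^{-1/4}$, so it is negligible.

\subsubsection*{Case 3: $\ld=q_+$ and $q_->\ell_+^{200}$}
Now the right side of \eqref{case2} is $O(C^m\ell_+^{1/2}q_-^{\delta/2})$. We show that the rule applies with $\theta=\ell_+^{1/2}q_-^{-\delta/2}$. This is enough, since $\ell_+^{1/2}q_-^{-1/40}\le q_-^{-1/80}\ell_+^{-2}$.

Let $r_0=q_-^{2\delta}$. For the words in which some $r_i$ exceeds $r_0$, the sum over that frequency gains a factor $r_0^{-1+\eta}\le q_-^{-\delta}$, as required. So we may assume that all $r_i\le r_0$.

Apply Lemma \ref{L:net} to $q_-b'$, with exponent $2$ and $\tau=q_-^{3/2-\delta}$. This gives $b'=b_0'+b_1'$, where $\|b_1'\|_{L^\infty}\le q_-^{1/2-\delta}$. The function $b_0'$ satisfies $\|b_0'\|\le q_-^{-1}$ and ranges over a fixed set of at most $\exp(Cq_-^{3\delta})$ functions. For $b_1'$, the bound \eqref{case2} improves by the required factor $q_-^{-\delta}$.

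It remains to treat $b_0'$. Fix $b_0'$, and fix the $c_i$ in the unit balls of $L^\infty$. Write $A_0=A+K_0^2$. The standard deviation of $Q$ is
\begin{align*}
\|G^{\frac12}\mathcal XG^{\frac12}\|_{\HS}
&\le\|G^{\frac12}B_1A^{\frac12}\|\;\|G^{\frac12}b_0'A_0^{-\frac12}\|_{\HS}\;\|A_0^{\frac12}B_2bA_0^{-\frac12}\|\;\|A_0^{\frac12}(1-P_{K_0})G^{\frac12}\|\\
&\les C^mr_0\,K_0^{-1/2}q_-^{-1}\|b\|_{L^\infty}.
\end{align*}
Here we used \eqref{hs}, and \eqref{mult} with the parameters $r_0$ and $K_0$.

Let $\{\chi_j\}$ be an orthonormal basis of $E_{q_+}$. Then $\sup_{\|b\|\le1}|Q(b)|\le\tilde Q:=(\sum_j|Q(\chi_j)|^2)^{1/2}$. Moreover $\tilde Q^2=\E_\gamma|Q(\gamma)|^2$, where $\gamma$ is the standard real Gaussian vector of $E_{q_+}$. Its pointwise variance is $O(q_+^3)$, so
\[
\E\|\gamma\|_{L^\infty}^2\les\E\|\gamma\|_{L^{\ell_+}}^2\les\ell_+q_+^3 .
\]
Therefore $\|\tilde Q\|_{L^2(\mu)}\les C^mr_0K_0^{-1/2}q_-^{-1}\ell_+^{1/2}q_+^{3/2}$.

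The choices of $b_0'$, and of the $c_i$ in $\frac12$-nets, number at most $e^n$ with $n\les(m+1)q_-^{6\delta}$. Each $\tilde Q$ is the norm of a Hilbert space valued polynomial of degree two. By hypercontractivity with exponent $n+4$, taking the maximum costs a factor $O(n+1)$ in $L^4(\mu)$. Since $\|b\|\le q_+^{-1}$, the resulting bound is
\[
C^mq_-^{8\delta}K_0^{-1/2}q_-^{-1}\ell_+^{1/2}q_+^{1/2}\les C^m\ell_+^{1/2}q_-^{17\delta/2-3/2}\le C^m\ell_+^{1/2}q_-^{-1}.
\]
This finishes Case 3 and the proof of Proposition \ref{P:block}. \qed

\section{Proof of Proposition \ref{P:apriori}}\label{S:end}

Fix $q\le\Ld^{64}$. We first replace $\vr_N$ and $\vr_{N'}$ by $\vr_L$ in the definition of $d_q$. By \eqref{dens} and \eqref{transf}, the error in $L^2(\PP)$ is $O(q^{-1}(q^3/L)^{1/2})=O(\Ld^{-1/2})$.

Now take the supremum over $a$ in Lemma \ref{L:decomp}. Apply Proposition \ref{P:block}, using $\|\psi_{\tq}\|\les d_{\tq}/\tq$. We obtain
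\begin{equation}\label{sys}
d_q(t)\les e_q(t)+\int_0^t\Big(\sum_{\tq\le L_1}k_{q\tq}(t,s)d_{\tq}(s)+q^{-\frac14}\log\Ld\,\Big(\sum_{\tq\le L_1}d_{\tq}(s)^2\Big)^{\frac12}\Big)ds .
\end{equation}
Here $\|e_q\|_{L^2(\Theta_R\times[0,T])}\les\Ld^{-1/2}$, and $k_{q\tq}$ is the right side of the bound in Proposition \ref{P:block}. Put
\[
\kappa=C\sum_{q\le\Ld^{64}}\ \sum_{\tq\le L_1}q_-^{1/160}\kappa_{q\tq}.
\]
By \eqref{kap}, $\|\kappa\|_{L^2(\Theta_R\times[0,T]^2)}\les1$.

\emph{Input frequencies $\tq\le\Ld^{64}$.} Take the $\ell^2$ norm in $q$, and bound the matrix $(k_{q\tq})$ by its Hilbert--Schmidt norm. For the unbalanced pairs,
\[
\Big(\sum_{q_+\le\Ld^{64}}\ \sum_{q_-\le\ell_+^{200}}\ell_+\ell_-\Big)^{1/2}\les\log\Ld\,\log\log\Ld .
\]
The matrix $(q_+^{-1/5})$ and the vector $(q^{-1/4})$ are square summable. Since $f\ge1$, these frequencies give the integral in \eqref{apriori}, with $\omega\les\log\Ld\log\log\Ld+\omega_1$.

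\emph{Input frequencies $\tq>\Ld^{64}$.} These occur in \eqref{sys} only if $L_1=(q\Ld)^{32}>\Ld^{64}$, that is, only if $q>\Ld$. Then $q_-=q>\Ld$, and the pair is not unbalanced when $\Ld$ is large. The total contribution of these frequencies is therefore at most
\[
C\Ld^{-1/160}\log\Ld\int_0^T\big(f(t)f(s)(\log\Ld+\omega_1)+\kappa(t,s)\big)\sum_{\tq\le\Ld^{2080}}d_{\tq}(s)\,ds .
\]
The last sum has norm $O(\log\Ld)$ in $L^2(\Theta\times[0,T])$. By the Cauchy--Schwarz inequality, the whole expression is $O(\Ld^{-1/200})$ in $L^1(\Theta_R;L^2_t)$. We include it in $e(t)$, together with $\sum_qe_q$.

This proves \eqref{apriori} with $c_0=1/200$, and hence Theorems \ref{T:main} and \ref{T:uniq}. \qed

\end{document}
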